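\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm-A}{Theorem~\ref{thm-A}}
\newtheorem*{thm-B}{Theorem~\ref{thm-B}}
\newtheorem*{thm-C}{Theorem~\ref{thm-C}}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth realization of minimal Cantor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the embeddings with vanishing derivative of Boro\'nski, Kupka and Oprocha, we determine which minimal homeomorphisms of the Cantor set occur as minimal sets of $C^1$ and of $C^\infty$ diffeomorphisms. The conditions are finite entropy and asymptotic $h$-expansiveness, respectively, and area preserving diffeomorphisms of any closed surface suffice.
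\end{abstract}
\maketitle

\section{Introduction}
We study the following realization problem.
\begin{que}\label{que:main}
Which minimal homeomorphisms of the Cantor set are conjugate to minimal sets of $C^1$, or of $C^\infty$, diffeomorphisms of closed manifolds?
\end{que}
This is a topological counterpart of the smooth realization problem of ergodic theory. After suspension it belongs to the problem of embedding minimal laminations in smooth foliations, studied for solenoids by Clark and Hurder \cite{CH}. The related problem of how smoothness constrains the entropy theory of a system goes back to \cite{BFF}; see also Boyle's list \cite{Boyle}. We say that a homeomorphism $T\colon X\to X$ of a compact metric space
\begin{itemize}
\item is a \emph{minimal Cantor system} if $X$ is a Cantor set and all orbits are dense;
\item \emph{embeds} in a map $F\colon M\to M$ if $F\circ\Phi=\Phi\circ T$ for a continuous injection $\Phi\colon X\to M$;
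\item is \emph{asymptotically $h$-expansive} if its tail entropy $h^*(T)$, the entropy that remains at arbitrarily small scales, is zero \cite{Mis}.
\end{itemize}
Two obstructions are classical. A $C^1$ map has finite entropy, and Buzzi \cite{Buzzi} proved, using Yomdin's theory \cite{Yomdin}, that a $C^\infty$ map is asymptotically $h$-expansive. On the positive side, subshifts embed in horseshoes, and odometers and their suspensions have been realized in several ways \cite{BF,MM,GST,CH}. One can also prescribe certain invariants, such as the simplex of invariant measures of a minimal set of a quadratic map \cite{CRL} or, in recent work of Lin and Tian, entropy functions of smooth diffeomorphisms \cite{LT}. To our knowledge no criterion for a general minimal Cantor system was known, even in zero entropy.

If the derivative need not be continuous, there is no obstruction. Extending an example of Ciesielski and Jasi\'nski \cite{CJ}, Boro\'nski, Kupka and Oprocha \cite{BKO} embedded all odometers, and several other systems, in $\R$ with derivative zero at every point. This was later done for all minimal Cantor systems and beyond \cite{BKO2,GO}. The idea of \cite{BKO} is to choose the geometry after the combinatorics, one generation of towers at a time. Each generation is placed at a much smaller scale than the previous one, and the map is made so flat at that scale that it may rearrange the cells arbitrarily.

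A $C^1$ map cannot be flat along a whole infinite minimal set. We apply the same idea at a single point, the intersection of the bases of the towers. By minimality every orbit passes close to this point, so all fine information about the orbit can be recorded there. For a diffeomorphism the derivative cannot vanish, and its role is taken by an eigenvalue of the linearized orbit equation. Our first result is a converse to Buzzi's theorem.
\begin{thm-A}
A minimal Cantor system embeds in a $C^\infty$ diffeomorphism of some closed manifold if and only if it is asymptotically $h$-expansive. In that case it embeds in an area preserving $C^\infty$ diffeomorphism of every closed surface.
\end{thm-A}
This covers all minimal Cantor systems of zero entropy and all uniquely ergodic ones of finite entropy. In class $C^1$ the classical obstruction is again the only one.
\begin{thm-B}
A minimal Cantor system embeds in a $C^1$ diffeomorphism of some closed manifold if and only if it has finite entropy. In that case it embeds in an area preserving $C^1$ diffeomorphism of every closed surface.
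\end{thm-B}
Downarowicz and Newhouse \cite{DN} found $C^1$ surface diffeomorphisms without symbolic extensions. By Theorem~\ref{thm-B} this can happen on a minimal set, as can every other conjugacy invariant behavior of minimal Cantor systems of finite entropy. Finally, on the line we can treat all the intermediate classes as well.
\begin{thm-C}
A minimal Cantor system embeds in a $C^1$ map of $\R$ if and only if it has finite entropy. For $1<\nu\leq\infty$, it embeds in a $C^\nu$ map of $\R$ if and only if it has zero entropy.
\end{thm-C}
For diffeomorphisms, the classes $C^\nu$ with $1<\nu<\infty$ are not settled here; see Question~\ref{que:last}.

Several tools come from elsewhere. The codes of Section~\ref{sec:prel} use Krieger's marker method \cite{Krieger}, in the manner of \cite{BFF,Bur17}. The first stage of our construction is the anti-integrable limit of Aubry and Abramovici \cite{AA}. Making hyperbolicity degenerate step by step near a critical point is familiar from Young's cocycles \cite{Young}, and small horseshoes at flat tangencies are the mechanism of \cite{DN}. The necessity of zero entropy in Theorem~\ref{thm-C} is essentially known (compare \cite{LW}), and we include a short proof.

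\section{Preliminaries}\label{sec:prel}
Throughout, $(X,T)$ is a minimal Cantor system. It has no periodic points, and all orbits visit a given nonempty open set with uniformly bounded gaps.

\subsection{Entropy}
Unless stated otherwise, partitions are finite and consist of clopen sets. Write $\cU^n=\bigvee_{0\leq j<n}T^{-j}\cU$, and let $N(\cV|\cU)$ be the largest number of cells of $\cV$ that meet one cell of $\cU$. Put
\[
h(\cV|\cU)=\lim_{n\to\infty}\frac1n\log N(\cV^n|\cU^n),\qquad h(T|\cU)=\sup_{\cV}h(\cV|\cU).
\]
The \emph{topological entropy} is $h(T)=h(T|\{X\})$ and the \emph{tail entropy} is $h^*(T)=\inf_{\cU}h(T|\cU)$. Refining $\cU$ does not increase $h(T|\cU)$. Since $h(T)\leq\log\#\cU+h(T|\cU)$, the condition $h^*(T)=0$ implies $h(T)<\infty$.

On general compact spaces $h$ and $h^*$ are defined with open covers \cite{Mis}. They are conjugacy invariants and do not increase on passing to a subsystem.

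\begin{thm}[{\cite[Theorem 3.2.9]{KH}, \cite{Buzzi}}]\label{thm:nec}
A Lipschitz self-map of a compact subset of a Riemannian manifold has finite entropy. A $C^\infty$ self-map of a closed manifold has zero tail entropy.
\end{thm}

\subsection{Codes}
\begin{lem}\label{lem:code}
Let $V$ be a clopen set that contains one of any $m$ consecutive points of any orbit. Let $q\geq2$ be an integer and suppose $h(\cV|\cU)<(\log q)/(2m)$. Then there are $R\geq 1$ and a locally constant function $\beta\colon X\to\{0,\ldots,q+1\}$, vanishing exactly off $V$, such that the $\cV$-cell of any $x$ is determined by the values $\beta(T^jx)$, $0\leq j\leq R$, and the $\cU$-cells of $T^jx$, $|j|\leq R$.
\end{lem}
\begin{proof}
Take $\ell\geq2$ so large that $N(\cV^n|\cU^n)\leq q^{\ell-1}$ for $n=2\ell m$. For each cell of $\cU^n$, assign distinct words of $\{1,\ldots,q\}^{\ell-1}$ to the cells of $\cV^n$ that meet it. Let $\omega(x)$ be the word assigned to the pair of cells containing $x$.

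Let $S$ be the first return map to $V$. Choose a nonempty clopen $W_0\subseteq V$ on which the return time $t$ under $S$ is at least $\ell$, and put
\[
W=\{S^{i\ell}x: x\in W_0,\ 0\leq i<\lfloor t(x)/\ell\rfloor\}.
\]
This set is clopen, and consecutive visits of an $S$-orbit to $W$ are at least $\ell$ and fewer than $2\ell$ steps apart. For $y\in W$ set $\beta(y)=q+1$ and $\beta(Sy)\ldots\beta(S^{\ell-1}y)=\omega(T^{-n}y)$. Set $\beta=1$ on the rest of $V$ and $\beta=0$ off $V$.

Given $x$, the least $j\geq1$ with $T^jx\in W$ satisfies $j\leq n$. The values of $\beta$ up to time $2n$ reveal $j$ and $\omega(T^{j-n}x)$. Together with the $\cU^n$-cell of $T^{j-n}x$ they give its $\cV^n$-cell, and hence the $\cV$-cell of $x$. So $R=2n$ works.
\end{proof}

The next two propositions are the only places where the entropy hypotheses are used in the constructions.

\begin{prop}\label{prop:gen}
Let $z\in X$. If $h^*(T)=0$, there is a function $b$ on $X$, with finitely many values and locally constant on $X\setminus\{z\}$, such that the sequence $(b(T^jx))_{j\in\Z}$ determines $x$. If $h(T)=0$, we can arrange that $(b(T^jx))_{j\geq0}$ determines $x$.
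\end{prop}
\begin{proof}
Choose disjoint nonempty clopen sets $V_k\subseteq X\setminus\{z\}$, $k\geq 1$, converging to $z$, and let $m_k$ correspond to $V_k$ as in Lemma~\ref{lem:code}. Choose partitions $\cU_k$ of mesh less than $1/k$ such that $V_k$ is a union of cells of $\cU_k$ and $h(T|\cU_k)<(\log2)/(2m_k)$. The lemma, with $V=V_k$, $q=2$, $\cV=\cU_{k+1}$ and $\cU=\cU_k$, gives a function $\beta_k$. Let $b(x)$ be the pair formed by the $\cU_1$-cell of $x$ and the number $\sum_k\beta_k(x)\leq3$.

Suppose we know $b$ and the $\cU_k$-cells along an orbit. Then we know the visits to $V_k$, hence the values of $\beta_k$, and hence the $\cU_{k+1}$-cells. By induction we know $x$. If $h(T)=0$, apply the lemma with $\cU=\{X\}$ instead. The same induction then uses only the forward orbit.
\end{proof}

\begin{prop}\label{prop:coord}
If $h(T)<\infty$, there are $K\geq2$ and a continuous injection $x\mapsto(x_n)_{n\geq0}$ of $X$ into the space of sequences over $\{0,\ldots,K-1\}$ such that, for every $n$, the first $n+1$ coordinates of $x$ determine the first $n$ coordinates of $Tx$ and of $T^{-1}x$.
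\end{prop}
\begin{proof}
Write $\cW[w]=\bigvee_{|j|\leq w}T^{-j}\cW$, which is $\{X\}$ for $w<0$. Fix $q\geq 2$ with $\log q>2h(T)$. Lemma~\ref{lem:code}, with $V=X$ and $\cU=\{X\}$, gives partitions $\cW_1=\{X\},\cW_2,\ldots$ with at most $q+1$ cells, and integers $R_k$, such that $\cW_{k+1}[R_k]$ refines $\cW_k$ and has mesh less than $1/k$. Put $S_k=\sum_{j<k}R_j$, $n_1=1$, $n_{k+1}=2n_k+S_k+1$, and
\[
w_k(n)=\min\{2(n-n_k),\,n+S_k\},\qquad \cQ_n=\bigvee_k\cW_k[w_k(n)].
\]
We have $w_k(n+1)-w_k(n)\in\{1,2\}$, so $\cQ_{n+1}$ refines $\cQ_n$, $T\cQ_n$ and $T^{-1}\cQ_n$. Also $\cQ_n=\{X\}$ for $n<n_2$, and the mesh of $\cQ_n$ tends to zero.

Let $n_{k+1}-1\leq n<n_{k+2}$. Then $w_k(n)=n+S_k$, so the $k$-th partition in the join refines all earlier ones, while those after the $(k+1)$-st are trivial. Thus $\cQ_n=\cW_k[w_k(n)]\vee\cW_{k+1}[w_{k+1}(n)]$. Any two consecutive integers not less than $n_2-1$ lie in one such range. Hence each cell of $\cQ_n$ contains at most $K=(q+1)^8$ cells of $\cQ_{n+1}$. Number these cells from $0$, and let $x_n$ be the number of the one containing $x$.
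\end{proof}

\section{Towers over a flat point}\label{sec:flat}
In this section we construct functions $u\colon X\to\R$ and $g\colon\R\to\R$ with
\[
u\circ T+u\circ T^{-1}=g\circ u\qquad\text{or}\qquad u\circ T=g\circ u.
\]
The first equation will give surface diffeomorphisms, and the second maps of the line.

Assume $h(T)<\infty$ and take the coordinates of Proposition~\ref{prop:coord}. Put $\lambda=2K$ and, for $x\neq y$, put $\rho(x,y)=\lambda^{-n}$, where $n$ is the least index with $x_n\neq y_n$. In this metric $T$ and $T^{-1}$ are $\lambda$-Lipschitz. Let $\cL$ be the space of real Lipschitz functions on $X$, with the norms
\[
\|f\|_s=\|f\|_\infty+s\Lip f,\qquad 0\leq s\leq1.
\]
Fix $z\in X$. All radii $r$ will have the form $\lambda^{-n}$, $n\geq 0$. The ball $B(r)=\{x:\rho(x,z)\leq r\}$ is clopen, and its distance from its complement exceeds $r$. If $P$ is its indicator, we write $[f]_r=P\cdot(f-f(z))$. For $0\leq s\leq r$ we have
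\begin{equation}\label{eq:basic}
\|P\|_s\leq2,\qquad \|[f]_r\|_s\leq4\|f\|_s,\qquad \|[f]_r\|_s\leq2r\Lip f.
\end{equation}

Let $\A$ be the algebra of series $A=\sum_{n\in\Z}A^{(n)}U^n$, with $A^{(n)}\in\cL$, for which the norms
\[
\|A\|_s=\sum_n\Bigl(\lambda^{2|n|}\|A^{(n)}\|_\infty+s\lambda^{|n|}\Lip A^{(n)}\Bigr),\qquad 0\leq s\leq 1,
\]
are finite. The product is given by $(aU^n)(fU^m)=a\cdot(f\circ T^n)U^{n+m}$, and $A$ acts on functions by $A(f)=\sum_nA^{(n)}\cdot(f\circ T^n)$. A function $f$ is identified with $fU^0$. From $\Lip(f\circ T^n)\leq\lambda^{|n|}\Lip f$ we get
\[
\|AA'\|_s\leq\|A\|_s\|A'\|_s,\qquad \|A(f)\|_s\leq\|A\|_s\|f\|_s.
\]
The norms increase with $s$. For $s>0$ they are equivalent and complete.

\begin{lem}\label{lem:local}
Let $A\in\A$ and $\kappa\in\{0,1\}$, and let $P$ be the indicator of $B(r)$. The following hold as $r\to0$.
\begin{enumerate}[(a)]
\item $\|PAP-A^{(0)}(z)P\|_r\to0$.
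\item Let $f_r\in\cL$ have bounded norms $\|f_r\|_{\kappa r}$. Suppose that for each $n\in\Z$ the function $f_r\circ T^n$ is constant on $B(r)$ once $r$ is small. Then $\|[A(f_r)]_r\|_{\kappa r}\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Both expressions are linear in $A$, and by \eqref{eq:basic} their norms are at most a constant times $\|A\|_1$. So it suffices to treat $A=aU^n$. In (a) the expression is $[a]_r$ if $n=0$. If $n\neq0$ it vanishes for small $r$, because $T^nz\neq z$. In (b) it equals $f_r(T^nz)[a]_r$ for small $r$. Now use the last inequality of \eqref{eq:basic}.
\end{proof}

Fix $L\in\{U+U^{-1},U\}$, $\kappa\in\{0,1\}$ and $0<\eps\leq1/100$. A \emph{label} of radius $r$ is a function $e\colon B(r)\to[0,1]$ with finitely many values, locally constant off $z$, that takes the value $e(z)$ only at $z$. If $\kappa=1$, we also require $e$ to be constant on a punctured neighborhood of $z$.

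Suppose that a label has been chosen for every radius. Given radii $1=r_0>r_1>\cdots$, let $B_k=B(r_k)$ and let $P_k$ be its indicator. Let $e_k$ be the label of radius $r_k$, and let $\sigma_k$ be the least distance between two distinct values of $e_k$. Put
\[
d_k=\begin{cases}0&\text{off }B_k,\\ e_k&\text{on }B_k\setminus B_{k+1},\\ e_k(z)&\text{on }B_{k+1},\end{cases}
\qquad\quad \delta_0=1,\quad\delta_{k+1}=\eps\sigma_k\delta_k.
\]
Each $d_k$ is locally constant. The next proposition says that we can displace $u$ by about $\delta_kd_k$ while changing the equation by only about $\eta_k\delta_k$, where $\eta_k$ tends to zero rapidly.

\begin{prop}\label{prop:main}
There are radii $r_k$, a continuous function $u\colon X\to\R$, and numbers $\eta_k=2^{-k^2}\eta_0>0$, $\tau_k\in(0,2\eta_k]$ and $c_k\in\R$ such that:
\begin{enumerate}[(i)]
\item $L(u)=\eta_0u-\sum_{k\geq0}\bigl(\eta_k\delta_kd_k+\tau_k(u-c_k)P_{k+1}\bigr)$;
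\item $|u-c_k|\leq\sigma_k\delta_k/8$ on $B_{k+1}$;
\item on $B_k$ we have
\[
u=\mathrm{const}+\delta_k\bigl(d_k+A_k(d_k)+f_k+\tilde f_k\bigr),
\]
where $A_k\in\A$, $\|A_k\|_{r_k}\leq\eps$, $\|f_k\|_{\kappa r_k}\leq\eps$ and $\|\tilde f_k\|_\infty\leq2\eps\sigma_k$;
\item if $\kappa=1$, then $e_k$ is constant on $B_{k+1}\setminus\{z\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\eta_0$ so large that $E_0=(1-L/\eta_0)^{-1}$ exists in $\A$ and $\|E_0-1\|_1\leq\eps/4$. Put $H_0=\eta_0-L$ and $u_0=0$. We construct $r_k$, elements $H_k,E_k\in\A$ and functions $u_k\in\cL$ with
\begin{gather}
H_kE_k=\eta_kP_k,\qquad E_k=E_kP_k,\label{eq:HE}\\
\|E_k-E_{k-1}P_k\|_{r_k}\leq2^{-k-2}\eps\quad(k\geq1),\label{eq:close}\\
\|[u_k]_{r_k}\|_{\kappa r_k}\leq\eps\delta_k.\label{eq:osc}
\end{gather}
These hold for $k=0$. Suppose that they hold up to $k$. Then
\[
E_k-P_k=\Bigl(E_0-1+\sum_{j=1}^k(E_j-E_{j-1}P_j)\Bigr)P_k,
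\]
and therefore
\begin{equation}\label{eq:EP}
\|E_k-P_k\|_{r_k}\leq\eps.
\end{equation}
In particular $\theta=E_k^{(0)}(z)$ is within $\eps$ of $1$. Put $\tau_k=(\eta_k-\eta_{k+1})/\theta$ and $\gamma=\tau_k/\eta_{k+1}$. The numbers $\gamma$, $\sigma_k$ and $\delta_{k+1}$ are now fixed. We regard $r=r_{k+1}$ as a parameter tending to zero and write $P=P_{k+1}$.

Let $H_{k+1}=H_k-\tau_kP$ and $Z=PE_kP-\theta P$. Then $Z=PZ=ZP$ and
\[
H_{k+1}E_kP=\eta_kP-\tau_k(\theta P+Z)=\eta_{k+1}P(1-\gamma Z).
\]
By Lemma~\ref{lem:local}(a), $\|Z\|_r\to0$. So for small $r$ a Neumann series defines
\[
E_{k+1}=E_kP(1-\gamma Z)^{-1}\in\A.
\]
It satisfies \eqref{eq:HE} for $k+1$. Moreover $\|E_{k+1}-E_kP\|_r\to0$, and in particular $\|E_{k+1}\|_r$ stays bounded.

Next put
\[
v_k=u_k+\delta_kE_k(d_k),\qquad c_k=v_k(z),\qquad u_{k+1}=v_k+\gamma E_{k+1}([v_k]_r).
\]
The function $d_k$ depends on $r$, and we check that Lemma~\ref{lem:local}(b) applies to it. It is constant on $B(r)$. For fixed $n\neq0$ and small $r$, the set $T^nB(r)$ misses $B(r)$ and lies in a neighborhood of $T^nz$ on which $e_k$, extended by zero, is constant. If $\kappa=0$, the norms are at most $1$. If $\kappa=1$ and $r$ is small, then $d_k$ is a fixed locally constant function plus a fixed multiple of $P$, so the norms are again bounded.

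By the lemma and \eqref{eq:basic}, $\|[v_k]_r\|_{\kappa r}\to0$. Hence $u_{k+1}-v_k$ and $[u_{k+1}]_r$ tend to zero in the same norms. We fix $r_{k+1}$ so small that (iv) holds, that \eqref{eq:close} and \eqref{eq:osc} hold for $k+1$, and that
\begin{equation}\label{eq:uv}
\|u_{k+1}-v_k\|_\infty\leq\eps\delta_{k+1}.
\end{equation}
This completes the induction.

By \eqref{eq:EP}, $\|v_k-u_k\|_\infty\leq(1+\eps)\delta_k$. With \eqref{eq:uv} and $\delta_{k+1}\leq\eps\delta_k$, this shows that $u_k$ and $v_k$ converge uniformly to one function $u$, and that
\[
\|u-v_k\|_\infty\leq2\delta_{k+1},\qquad\|u-u_k\|_\infty\leq2\delta_k.
\]
So (iii) holds with $A_k=E_k-P_k$, $f_k=[u_k]_{r_k}/\delta_k$ and $\tilde f_k=(u-v_k)/\delta_k$. On $B_{k+1}$,
\[
|u-c_k|\leq|u-u_{k+1}|+|u_{k+1}-u_{k+1}(z)|+|u_{k+1}(z)-v_k(z)|\leq3\delta_{k+1},
\]
which gives (ii). Finally, \eqref{eq:HE} yields
\begin{align*}
H_{k+1}(u_{k+1})&=H_k(v_k)-\tau_kP_{k+1}v_k+\tau_kP_{k+1}(v_k-c_k)\\
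&=H_k(u_k)+\eta_k\delta_kd_k-\tau_kc_kP_{k+1}.
\end{align*}
Sum over $k<N$, substitute $H_N=\eta_0-L-\sum_{k<N}\tau_kP_{k+1}$, and let $N\to\infty$. This gives (i).
\end{proof}

If the labels can be read from the values of $u$, then the right side of (i) is a differentiable function of $u$.

\begin{prop}\label{prop:g}
In Proposition~\ref{prop:main}, suppose that for every $k$
\begin{equation}\label{eq:read}
|u(x)-u(y)|\geq\tfrac12\delta_k|d_k(x)-d_k(y)|\qquad(x,y\in B_k).
\end{equation}
Then $u(x)$ determines all the numbers $P_k(x)$ and $d_k(x)$, and $L(u)=g\circ u$ for a $C^1$ function $g\colon\R\to\R$. If $\inf_k\sigma_k>0$, then $g$ is $C^\infty$.
\end{prop}
\begin{proof}
The numbers $s_k=\sigma_k\delta_k$ decrease. Let $x\in B_{k+1}$ and $y\notin B_{k+1}$. Then $y\in B_j\setminus B_{j+1}$ for some $j\leq k$, so $|d_j(x)-d_j(y)|\geq\sigma_j$. By \eqref{eq:read},
\begin{equation}\label{eq:sep}
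|u(x)-u(y)|\geq s_k/2\qquad(x\in B_{k+1},\ y\notin B_{k+1}).
\end{equation}
Since $s_{k-1}\geq\delta_k$ for $k\geq1$, inequality \eqref{eq:read} extends to all $x,y\in X$. The first assertion follows.

We can thus write $d_k=D_k\circ u$, where $D_k\colon u(X)\to[0,1]$ is locally constant and $(2/\delta_k)$-Lipschitz. If $D_k$ takes different values at the ends of a gap $(t_1,t_2)$ of $u(X)$, then $t_2-t_1\geq s_k/2$ by \eqref{eq:read} and \eqref{eq:sep}. Fix a smooth $\psi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. On each of these finitely many gaps put
\[
D_k(t)=D_k(t_1)+\bigl(D_k(t_2)-D_k(t_1)\bigr)\,\psi\Bigl(\frac{t-t_1}{t_2-t_1}\Bigr),
\]
and extend $D_k$ by constants to the other components of $\R\setminus u(X)$. The result is smooth, and $\delta_k|D_k^{(m)}|\leq C_ms_k^{1-m}$ for $m\geq1$. Here and below the constants $C_m$, $C_m'$ do not depend on $k$.

Fix a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. By (ii) and \eqref{eq:sep}, $P_{k+1}=\chi((u-c_k)/s_k)$. So the $k$-th summand in (i) is $\phi_k\circ u$, where
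\[
\phi_k(t)=\eta_k\delta_kD_k(t)+\tau_k(t-c_k)\,\chi\Bigl(\frac{t-c_k}{s_k}\Bigr).
\]
We have $|\phi_k|\leq2\eta_k$ and $|\phi_k^{(m)}|\leq C_m'\eta_ks_k^{1-m}$ for $m\geq1$. Hence the series $g(t)=\eta_0t-\sum_k\phi_k(t)$ converges in $C^1$. If $\inf_k\sigma_k>0$, then $1/s_k$ grows at most exponentially. As $\eta_k=2^{-k^2}\eta_0$, the series then converges in every $C^m$.
\end{proof}

\section{Minimal sets of $C^\infty$ diffeomorphisms}
For smooth realizations all the labels are restrictions of one function, and sup norm estimates suffice.

\begin{prop}\label{prop:smooth}
Let $h(T)<\infty$ and $L\in\{U+U^{-1},U\}$. Let $b$ be a function on $X$ with finitely many values that is locally constant off $z$. Then there are a continuous $u\colon X\to\R$ and $g\in C^\infty(\R)$ such that $L(u)=g\circ u$ and $u(x)$ determines $b(x)$.
\end{prop}
\begin{proof}
We may assume that $b$ has values in $[0,1]$ and takes the value $b(z)$ only at $z$. Let $\sigma$ be the least distance between distinct values of $b$. Apply Proposition~\ref{prop:main} with $\kappa=0$, $\eps=\sigma/100$ and the labels $b|_{B(r)}$. Then $\sigma_k\geq\sigma$.

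In (iii) we have $\|A_k(d_k)+f_k+\tilde f_k\|_\infty\leq4\eps$. If $x,y\in B_k$ and $D=|d_k(x)-d_k(y)|>0$, then $D\geq\sigma$, and so
\[
|u(x)-u(y)|\geq\delta_k(D-8\eps)\geq\delta_kD/2.
\]
Thus Proposition~\ref{prop:g} applies and gives a $C^\infty$ function $g$. The numbers $P_k(x)$ and $d_k(x)$ determine $b(x)$.
\end{proof}

\begin{lem}\label{lem:surface}
Let $\nu\in\{1,\infty\}$ and $g\in C^\nu(\R)$. Suppose that a continuous $u\colon X\to\R$ satisfies $u\circ T+u\circ T^{-1}=g\circ u$, and that $(u(T^jx))_{j\in\Z}$ determines $x$. Then $T$ embeds in an area preserving $C^\nu$ diffeomorphism of any closed surface with a smooth area element.
\end{lem}
\begin{proof}
The map $F(s,t)=(g(s)-t,s)$ is a $C^\nu$ diffeomorphism of $\R^2$, and $\Phi(x)=(u(x),u(T^{-1}x))$ satisfies $F\circ\Phi=\Phi\circ T$. So $\Phi(x)$ determines every $u(T^jx)$, and $\Phi$ is injective.

Now $F$ is the rotation $(s,t)\mapsto(-t,s)$ followed by the shear $(s,t)\mapsto(s+g(t),t)$. Both are time-one maps of Hamiltonians of class $C^{\nu+1}$. Multiply these Hamiltonians by a smooth compactly supported function equal to $1$ on a large disc. The composition of the new time-one maps is a compactly supported area preserving $C^\nu$ diffeomorphism that agrees with $F$ on $\Phi(X)$. After conjugation by a homothety, its support fits in an area preserving chart of the surface.
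\end{proof}

\begin{thm}\label{thm-A}
A minimal Cantor system embeds in a $C^\infty$ diffeomorphism of some closed manifold if and only if it is asymptotically $h$-expansive. In that case it embeds in an area preserving $C^\infty$ diffeomorphism of every closed surface.
\end{thm}
\begin{proof}
Necessity follows from Theorem~\ref{thm:nec}. If $h^*(T)=0$, then $h(T)<\infty$. Take $b$ from Proposition~\ref{prop:gen} and apply Proposition~\ref{prop:smooth} with $L=U+U^{-1}$. The sequence $(u(T^jx))_{j\in\Z}$ determines $(b(T^jx))_{j\in\Z}$, and hence $x$. Lemma~\ref{lem:surface} concludes the proof.
\end{proof}

\begin{cor}
A minimal Cantor system that has zero entropy, or is uniquely ergodic with finite entropy, embeds in an area preserving $C^\infty$ diffeomorphism of every closed surface.
\end{cor}
\begin{proof}
In the first case $h^*(T)\leq h(T)=0$. In the second we use the tail variational principle \cite{Dow}: if $h(T)<\infty$ and $\cU_k$ are successively finer partitions with mesh tending to zero, then
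\[
h^*(T)=\lim_k\sup_\mu\bigl(h_\mu(T)-h_\mu(T,\cU_k)\bigr),
\]
where $\mu$ ranges over invariant probability measures. With only one such measure the limit is zero.
\end{proof}

\section{Minimal sets of $C^1$ diffeomorphisms}
When the tail entropy is positive, the labels must carry more and more information. We let them copy long blocks of coordinates, and use the Lipschitz estimates to read them.

\begin{prop}\label{prop:C1}
Let $h(T)<\infty$ and $L\in\{U+U^{-1},U\}$. There are a continuous $u\colon X\to\R$ and $g\in C^1(\R)$ such that $L(u)=g\circ u$ and $(u(T^jx))_{j\geq0}$ determines $x$.
\end{prop}
\begin{proof}
For $r=\lambda^{-n}$, choose $N\geq1$ such that every forward orbit meets $B(r)$ by time $N$. Put
\[
a(x)=\sum_{i=n}^{n+N-1}x_i\lambda^{n-i-1}\quad\text{on }B(r),\qquad a=0\quad\text{off }B(r).
\]
Since $(K-1)/(\lambda-1)<1/2$, we have $0\leq a\leq1/2$ and $r\Lip a\leq1/2$. For the same reason, if $x,y\in B(r)$ first differ at an index $i<n+N$, then
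\begin{equation}\label{eq:lower}
|a(x)-a(y)|\geq\tfrac12\lambda^{n-i-1}=\frac{\rho(x,y)}{2\lambda r}.
\end{equation}
The values of $a$ are multiples of $\lambda^{-N}$. Define the label of radius $r$ to be $a$ off $z$ and $a(z)+\lambda^{-N}/2$ at $z$. Apply Proposition~\ref{prop:main} with $\kappa=1$ and $\eps=1/(100\lambda)$. Write $a_k$ and $N_k$ for the objects attached to $r_k$. Then $\sigma_k=\lambda^{-N_k}/2$, and by (iv)
\[
d_k=a_k+\sigma_kP_{k+1}.
\]

To verify \eqref{eq:read}, let $x,y\in B_k$ and $D=|d_k(x)-d_k(y)|>0$, so that $D\geq\sigma_k$. Either $\rho(x,y)/r_k\leq\lambda^{-N_k}=2\sigma_k$, or \eqref{eq:lower} gives $\rho(x,y)/r_k\leq2\lambda(D+\sigma_k)$. In both cases
\[
\rho(x,y)/r_k\leq4\lambda D.
\]
Split the error term of (iii) into $A_k(a_k)+f_k$ and $\sigma_kA_k(P_{k+1})+\tilde f_k$. The first part has $\|\cdot\|_{r_k}$-norm at most $2\eps$, so its values at $x$ and $y$ differ by at most $8\eps\lambda D$. The second has sup norm at most $3\eps\sigma_k\leq3\eps D$. Therefore
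\[
|u(x)-u(y)|\geq\delta_kD(1-8\eps\lambda-6\eps)\geq\delta_kD/2,
\]
and Proposition~\ref{prop:g} provides $g$.

Suppose that $u(T^jx)=u(T^jy)$ for all $j\geq0$. Given $k$, choose $0\leq j\leq N_k$ with $T^jx\in B_k$. The functions $P_k$, $P_{k+1}$ and $d_k$ agree at $T^jx$ and $T^jy$. So both points lie in $B_k$ and have the same value of $a_k$. By \eqref{eq:lower}, $\rho(T^jx,T^jy)\leq\lambda^{-N_k}r_k$, and hence $\rho(x,y)\leq r_k$. As $k$ is arbitrary, $x=y$.
\end{proof}

\begin{thm}\label{thm-B}
A minimal Cantor system embeds in a $C^1$ diffeomorphism of some closed manifold if and only if it has finite entropy. In that case it embeds in an area preserving $C^1$ diffeomorphism of every closed surface.
\end{thm}
\begin{proof}
Necessity follows from Theorem~\ref{thm:nec}. For sufficiency, combine Proposition~\ref{prop:C1} for $L=U+U^{-1}$ with Lemma~\ref{lem:surface}.
\end{proof}

\section{Maps of the line}
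We return to the setting of \cite{BKO}, now asking for a continuous derivative. Recall that $T$ is invertible, although the map of $\R$ need not be.

\begin{thm}\label{thm-C}
A minimal Cantor system embeds in a $C^1$ map of $\R$ if and only if it has finite entropy. For $1<\nu\leq\infty$, it embeds in a $C^\nu$ map of $\R$ if and only if it has zero entropy.
\end{thm}
\begin{proof}
Take $L=U$. If $u\circ T=g\circ u$, then $u(x)$ determines $(u(T^jx))_{j\geq0}$. So when $h(T)<\infty$, the function $u$ of Proposition~\ref{prop:C1} embeds $T$ in a $C^1$ map. When $h(T)=0$, Propositions~\ref{prop:gen} and~\ref{prop:smooth} embed it in a $C^\infty$ map in the same way. Finite entropy is necessary by Theorem~\ref{thm:nec}.

It remains to consider a map $g$ whose derivative is locally $\alpha$-H\"older, $0<\alpha\leq1$, and which restricts to a homeomorphism of a compact set $Y\subseteq\R$. Suppose that $g|_Y$ has positive entropy. By the variational principle it has an ergodic measure $\mu$ with $h_\mu>0$. Ruelle's inequality \cite{Ruelle} says that $h_\mu\leq\max\{\Lambda,0\}$, where $\Lambda=\int\log|g'|\,d\mu$. So $\Lambda>0$ and $\log|g'|$ is integrable.

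For small $c>0$ the function $\varrho(y)=c|g'(y)|^{1/\alpha}$ is at most $1$ on $Y$, and the H\"older condition gives
\begin{equation}\label{eq:expand}
|g(t)-g(y)|\geq e^{-\Lambda/2}|g'(y)|\,|t-y|\qquad(y\in Y,\ |t-y|\leq\varrho(y)).
\end{equation}
Following Ma\~n\'e \cite{Mane}, cut each set $Y_n=\{e^{-n-1}<\varrho\leq e^{-n}\}$ into $O(e^n)$ Borel pieces of diameter at most $e^{-n-1}$. Since $\sum_n n\mu(Y_n)<\infty$, the resulting countable partition $\mathcal P$ has finite entropy.

By \eqref{eq:expand} and the ergodic theorem, almost every $y$ is the only point with its forward $\mathcal P$-itinerary. Thus $\bigvee_{n\geq0}g^{-n}\mathcal P$ generates the Borel sets of $Y$ modulo $\mu$. So does $\bigvee_{n\geq1}g^{-n}\mathcal P$, because $g|_Y$ is invertible. Hence $h_\mu=H_\mu(\mathcal P\,|\bigvee_{n\geq1}g^{-n}\mathcal P)=0$, a contradiction.
\end{proof}

For surface diffeomorphisms of class $C^2$, asymptotic $h$-expansiveness is sufficient by Theorem~\ref{thm-A}. Being a factor of a subshift is necessary, by a theorem of Burguet \cite{Bur11}.

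\begin{que}\label{que:last}
Does every minimal Cantor system that is a factor of a subshift embed in a $C^2$ surface diffeomorphism?
\end{que}

\end{document}
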